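# Statistical Inference with Fully Trained Shallow ReLU Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** A shallow network trained with weight decay selects its hidden units using the responses, so the distribution theory of linear sieves does not apply to it. We derive its limit law in nonparametric regression, for ReLU networks without biases whose input directions fill the sphere $\mathbb S^d$, $d\ge2$. For every regression function in the Barron space, the error of any approximate global minimizer is asymptotically centered Gaussian at all but a vanishing fraction of inputs, at the minimax rate $n^{-(d+3)/(4d+6)}$. The limiting variance is positive almost everywhere, and the rescaled test error converges to a constant. No eigenvalue, nondegeneracy or undersmoothing condition is imposed. We obtain feasible confidence intervals centered at the trained network. They have length $o_P(n^{-1/4})$ in every dimension and asymptotically cover the regression function at exactly the nominal fraction of inputs. For square-integrable sources, an $\ell_1$-penalized random weight network with $o(\sqrt n)$ units is asymptotically equivalent to the fully trained one.

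## 1 Introduction

Shallow ReLU networks trained with weight decay are regression estimators in which both layers are fitted to the data. At large width, training is equivalent to least squares with a total variation penalty on a measure over hidden units (Bach, 2017; Ongie et al., 2020; Parhi and Nowak, 2023). Over balls of the associated Barron space on a $d$-dimensional domain, Parhi and Nowak (2023) show that the estimator attains, up to logarithms, the minimax $L^2$ rate
$$r_n:=n^{-(d+3)/(4d+6)} .$$
A rate does not provide a confidence interval. This paper determines the limit law of the error.

When the hidden layer is sampled and then frozen, the estimator is linear in the responses. Ballarin, Gonon and Grigoryeva (2026) prove Gaussian limits for ridge regression with such random weight neural networks (RWNNs). They impose conditions on covariance stability, on a directional Rayleigh quotient, and on the ridge bias. They also show that the feature covariance matrix becomes ill-conditioned for every choice of bounded hidden weights, trained ones included, but their inference covers random weights only. Kernel ridge regression is treated by Singh and Vijaykumar (2023) and Tuo and Zou (2024).

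For trained networks, asymptotic normality is known for $\sqrt n$-estimable functionals (Chen and White, 1999; Farrell et al., 2021). Horel and Giesecke (2020) base significance tests on a function-space limit described through the maximizer of a Gaussian process. Inference on function values has relied on averaging many networks fitted to subsamples (Wu and Politis, 2024; Meng and Li, 2025), or on intervals supported by risk bounds (Madrid Padilla et al., 2024). Mean-field central limit theorems concern fluctuations in the width (Descours et al., 2026). Sup-norm rates are studied by Peng (2026) and by Ding et al. (2026), who find a curse of dimensionality for ReLU least squares. We know of no earlier Gaussian limit for the values of a single fully trained network in a nonparametric model.

Such a limit is not suggested by the univariate case. There the estimator is a locally adaptive spline (Mammen and van de Geer, 1997), and the closely related convex least squares estimator has a non-Gaussian limit (Groeneboom et al., 2001). Our proof does not linearize the estimator. Its dual is an obstacle problem on the space of hidden units, and we show that this problem splits, up to a small error, into independent problems on small cells. For $d\ge2$, the prediction at $x$ receives contributions from all cells of units whose kinks pass near $x$. The number of these cells diverges, and their sum is Gaussian. Comparing minimizers through cell energies is an idea from stochastic homogenization (Dal Maso and Modica, 1986; Armstrong et al., 2019).

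### 1.1 Preview of contributions

First, Theorem 3.1 gives the Gaussian limit and the limit of the test error for every Barron function. Negligibility of the bias and positivity of the variance are both proved.

Second, Theorem 3.2 gives feasible intervals. Their coverage is exact at most inputs. It is also exact across the function in the sense of Wahba (1983); see also Cai et al. (2014).

Third, Theorem 4.1 shows that a lasso on random features solves the full training problem to the required accuracy. This gives a convex algorithm for the estimator, and it gives RWNN inference under primitive conditions.

Section 2 describes the model, Sections 3 and 4 state the results, and Section 5 concludes. All proofs are in Appendices A–D.

### 1.2 Notation

We fix $d\ge2$ and write $\mathbb S=\mathbb S^d\subset\mathbb R^{d+1}$. Unmarked integrals, the inner product $\langle\cdot,\cdot\rangle$ and the norms $\|\cdot\|_t$ refer to the uniform probability measure on $\mathbb S$, and $\|\cdot\|=\|\cdot\|_2$. For a measure, $\|\cdot\|_1$ is the total variation norm. Functions on $\mathbb S$ are extended by $g(tx)=tg(x)$ for $t>0$. We write $\Phi$ for the standard normal distribution function, $z_\alpha$ for its quantiles, and $\mathcal W_2$ for the quadratic Wasserstein distance. Constants $c,C$ and those implicit in $\lesssim$ do not depend on $n$.

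## 2 Model and trained networks

### 2.1 Nonparametric regression model

We observe $n$ i.i.d. copies of $(X,Y)\in\mathbb R^{d+1}\times\mathbb R$, where $Y=h(X)+\epsilon$ and $\mathbb E[\epsilon\mid X]=0$. The law of $X$ is denoted by $P_X$.

**Assumption 1 (Design and errors).** Almost surely, $0<|X|\le C$ and $\mathbb E[|\epsilon|^{d+3}\mid X]\le C$. There are continuous positive functions $p,q$ on $\mathbb S$ such that, for all bounded measurable $g$ on $\mathbb S$,
$$\mathbb E[g(X)^2]=\int pg^2,\qquad \mathbb E[\epsilon^2g(X)^2]=\int qg^2 .$$

The last condition holds if $X$ has a continuous positive density on $\mathbb S$, or on a centered ball or cube, and the conditional variance is continuous and positive.

### 2.2 Shallow networks and the Barron space

We consider networks with a linear skip connection,
$$g(x)=c^\top x+\sum_{k=1}^KW_k(A_k^\top x)_+ .$$
Since $t_+=(|t|+t)/2$, their infinite-width versions are the functions
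$$g(x)=c^\top x+T\mu(x),\qquad T\mu(x):=\tfrac12\int|\theta^\top x|\,d\mu(\theta),$$
where $\mu$ is a finite even signed measure on $\mathbb S$. These functions form the *Barron space* $\mathcal B$. The *source* $\mu$ is determined by $g$, by (A.1) below, and we set $\|g\|_{\mathcal B}=\|\mu\|_1$.

**Assumption 2 (Source condition).** $h\in\mathcal B$.

We write the source of $h$ as $\mu=f\,d\theta+\mu_{\rm s}$, with $f\in L^1$ and $\mu_{\rm s}$ singular. Neither part is required to have any regularity.

### 2.3 Weight decay estimator

The training criterion is
$$\mathcal L_n=\frac1n\sum_{i=1}^n(Y_i-g(X_i))^2+\lambda_n\sum_{k=1}^K\bigl(W_k^2+|A_k|^2\bigr).$$

**Assumption 3 (Training).** The possibly data-dependent penalty $\lambda_n>0$ satisfies $\lambda_n/r_n^2\to\ell\in(0,\infty)$ in probability. The estimator $\hat h_n$ is a network whose criterion is at most $\inf\mathcal L_n+o_P(r_n^2)$, where the infimum is over all widths and parameters.

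A network $g$ has criterion at least
$$\widetilde{\mathcal L}_n(g):=\frac1n\sum_{i=1}^n(Y_i-g(X_i))^2+2\lambda_n\|g\|_{\mathcal B}.$$
Conversely, Carathéodory's theorem shows that every $g\in\mathcal B$ agrees on the sample with a network of width $n+1$ satisfying $\sum_k|W_k||A_k|\le\|g\|_{\mathcal B}$. Rescaling to $|W_k|=|A_k|$ gives $\inf\mathcal L_n=\inf_{\mathcal B}\widetilde{\mathcal L}_n$. In particular, global minimizers of any width $K>n$ satisfy the optimization requirement in Assumption 3.

## 3 Inference with trained networks

### 3.1 Asymptotic normality

**Theorem 3.1 (Gaussian limit).** *Let Assumptions 1–3 hold. There is a function $s\in L^2(\mathbb S)$, positive almost everywhere and depending only on $(p,q,\ell,f)$, such that the standardized error*
$$t_n(x):=\frac{\hat h_n(x)-h(x)}{r_n\,s(x)}$$
*has the following properties.*

*(i) Its sampling distribution is asymptotically standard normal at most inputs:*
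$$\int\sup_{t\in\mathbb R}\bigl|\mathbb P(t_n(x)\le t)-\Phi(t)\bigr|\,dx\to0 .$$

*(ii) Given the training data, it is asymptotically standard normal at a new input:*
$$\sup_{t\in\mathbb R}\bigl|P_X\{x:t_n(x)\le t\}-\Phi(t)\bigr|\to0\quad\text{in probability.}$$

*(iii) The test error satisfies $r_n^{-2}\int(\hat h_n-h)^2\,dP_X\to\int ps^2$ in probability.*

*Any two estimators satisfying Assumption 3 with the same $\ell$ differ by $o_P(r_n)$ in $L^2$. All conclusions remain true, with the same $s$, if $h$ is replaced by $h_n\in\mathcal B$ with $\|h_n-h\|_{\mathcal B}\to0$.*

**Remark 1 (Exceptional inputs are unavoidable).** No estimator satisfies such a theorem at a prescribed point $x_0$. Take Gaussian errors and $\rho=n^{-1/(2d+3)}/\log n$. Let $h_n$ be the reproducing kernel at $x_0$ of the even polynomials of degree at most $1/\rho$, normalized so that $\|h_n\|=n^{-1/2}$. By (A.1),
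$$\|h_n\|_{\mathcal B}\lesssim n^{-1/2}\rho^{-(d+3)/2}\to0,\qquad h_n(x_0)\asymp n^{-1/2}\rho^{-d/2}=r_n(\log n)^{d/2}.$$
The Kullback–Leibler divergence between the samples under $0$ and $h_n$ is bounded. By Le Cam's two-point lemma, the error at $x_0$ cannot be $O_P(r_n)$ under both.

### 3.2 Feasible inference

Let $B_n\to\infty$ and $N=\lfloor n/B_n\rfloor\to\infty$. Apply the training procedure for sample size $N$ independently to $B_n$ disjoint subsamples. Let $\mathrm{IQR}_n(x)$ be the interquartile range of the resulting predictions at $x$, and put
$$\hat\sigma_n(x)=\frac{r_n}{r_N}\,\frac{\mathrm{IQR}_n(x)}{2z_{3/4}},\qquad \mathrm{CI}_n(x)=\bigl[\hat h_n(x)\pm z_{1-\alpha/2}\,\hat\sigma_n(x)\bigr].$$
The center is the network trained on the full sample, without correction.

**Theorem 3.2 (Exact coverage).** *Under Assumptions 1–3, $\hat\sigma_n(x)/(r_ns(x))\to1$ in $\mathbb P\otimes dx$-measure. For every $\alpha\in(0,1)$,*
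$$\int\bigl|\mathbb P(h(x)\in\mathrm{CI}_n(x))-(1-\alpha)\bigr|\,dx\to0,$$
*and $P_X\{x:h(x)\in\mathrm{CI}_n(x)\}\to1-\alpha$ in probability.*

## 4 Random weight networks with an $\ell_1$ penalty

Draw $\theta_1,\dots,\theta_{K_n}$ i.i.d., independently of the data, from a density on $\mathbb S$ that is bounded away from zero. Let $\hat h_n^{\rm RW}$ be the network obtained by minimizing
$$\frac1n\sum_{i=1}^n\Bigl(Y_i-c^\top X_i-\sum_kW_k(\theta_k^\top X_i)_+\Bigr)^2+2\lambda_n\sum_k|W_k|$$
over $c$ and $W$. After its two layers are balanced, this criterion equals $\mathcal L_n$.

**Theorem 4.1 (Equivalence with the trained network).** *Let Assumption 1 hold, let $h\in\mathcal B$ have source $f\,d\theta$ with $f\in L^2$, and let $\lambda_n$ be as in Assumption 3. Suppose that*
$$\frac{K_n}{n^{d/(2d+3)}\log n}\to\infty .$$
*Then $\hat h_n^{\rm RW}$ satisfies Assumption 3. Hence Theorems 3.1 and 3.2 apply to it for this $h$, and its $L^2$ distance from any fully trained network is $o_P(r_n)$.*

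The limit depends neither on the sampling density nor on the conditioning of the features. The source condition includes the spherical counterpart of the Hölder source condition of Ballarin, Gonon and Grigoryeva (2026).

## 5 Conclusion

A shallow ReLU network trained with weight decay has an asymptotically unbiased Gaussian error at most inputs, at the minimax rate, and its standard error can be estimated from the data.

The results have three limitations. They concern approximate global minimizers and make no claim about gradient descent. The variance is characterized through cell problems, without a closed form or a rate of convergence. Finally, the input directions must fill the sphere. A network with biases on a bounded domain corresponds to a design on only part of the sphere, and we do not treat that case.

# Appendix

Throughout, we set
$$m=\frac{d+3}2,\qquad\delta=n^{-1/(2d+3)},\qquad T_\delta=\delta^{-m}T,$$
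so that $r_n=\delta^m$ and $n^{-1/2}=\delta^{m+d/2}$. The even parts of $p$ and $q$ are denoted by $\bar p$ and $\bar q$.

## A Localized kernels on the sphere

Let $\Pi_l$ be the projection onto spherical harmonics of degree $l$. Its rank $d_l$ is asymptotic to a constant times $l^{d-1}$. The kernel of $\sum a_l\Pi_l$ is bounded by $\sum|a_l|d_l$, and each of its rows has squared norm $\sum|a_l|^2d_l$. Put $\Lambda=\sum l\,\Pi_l$ and $F=\sum i^l\Pi_l$. On even functions, $F$ is a real orthogonal involution.

We use two classical facts. First (Bach, 2017, Appendix D), for a constant $c_d>0$,
$$T=\sum_{l\text{ even}}\tau_l\Pi_l,\qquad\tau_l\neq0,\qquad\tau_l=c_d(-1)^{l/2+1}l^{-m}\bigl(1+O(1/l)\bigr).\tag{A.1}$$
Second (Dai and Xu, 2013, Section 2.6), if $g\in C_c^\infty([0,\infty))$ is constant near zero, then
$$|\nabla^j g(\delta\Lambda)(x,y)|\lesssim\delta^{-d-j}(1+|x-y|/\delta)^{-d-2},\qquad j=0,1,2.\tag{A.2}$$
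This holds for all $\delta\in(0,1]$, with a constant that depends only on $d$, the support of $g$, and finitely many of its derivatives.

Fix a smooth $\varphi$ with $1_{[0,1]}\le\varphi\le1_{[0,2]}$ on $[0,\infty)$, and let $P_M=\varphi(\delta\Lambda/M)$ for $M\in\{1,2,4,\dots\}$. The kernel of $P_M$ integrates to one. For $g\in C_c^\infty(0,\infty)$, that of $g(\delta\Lambda)$ integrates to zero. Since $|\theta^\top x|$ is Lipschitz, (A.2) gives the kernel bounds
$$|(I-P_M)T_\delta(\theta,x)|\lesssim\delta^{1-m}/M,\qquad|g(\delta\Lambda)T_\delta(\theta,x)|\lesssim\delta^{1-m}.\tag{A.3}$$

Call a family of integral operators $S=S_\delta$ *local* if both of the following hold.

- $|S(\theta,\theta')|\lesssim\delta^{-d}(1+|\theta-\theta'|/\delta)^{-d-2}$.
- If $\theta_\delta\to\theta$ and $(\theta'_\delta-\theta_\delta)/\delta\to z$, then $\delta^dS(\theta_\delta,\theta'_\delta)$ has a limit depending only on $(\theta,z)$.

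Sums and adjoints of local families are local. So are products, by the convolution inequality for the majorant and dominated convergence in rescaled normal coordinates.

We identify even functions with functions on the projective space $\mathbb S/\pm$. A local family that preserves parity acts on them through its symmetrized kernel, which has the same two properties on $\mathbb S/\pm$.

**Lemma A.1.** *Let $g\in C_c^\infty(0,\infty)$ and let $w$ be a polynomial, acting by multiplication.*

*(i) The families $g(\delta\Lambda)$, $F^{-1}wFg(\delta\Lambda)$ and, for fixed $M$, $P_M$ are local.*

*(ii) The kernel $\psi$ of $Fg(\delta\Lambda)$ on even functions satisfies $\|\psi(x,\cdot)\|^2\lesssim\delta^{-d}$ and $|\psi|\lesssim\delta^{1/2-d}$.*

*Proof.* (i) For points at angle $\phi$, the addition formula and Laplace's integral for Gegenbauer polynomials give
$$g(\delta\Lambda)(x,y)=\sum_lg(\delta l)\,d_l\,\mathbb E(\cos\phi+i\omega_1\sin\phi)^l,$$
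with $\omega$ uniform on $\mathbb S^{d-1}$. After multiplication by $\delta^d$, this is a convergent Riemann sum whenever $\phi/\delta$ converges. With (A.2), this proves locality of $g(\delta\Lambda)$ and $P_M$. The rescaled gradients also converge, because the rescaled second derivatives are bounded.

For a harmonic $y$ of degree $l$, write $x_jy=y^++y^-$ with $y^\pm$ of degree $l\pm1$. In terms of the solid harmonic extension, $y^-=\partial_jy/(2l+d-1)$. The $j$th component of the tangential gradient is therefore $\nabla_jy=\partial_jy-lx_jy=(l+d-1)y^--ly^+$. Since $F^{-1}x_jFy=i(y^--y^+)$, we obtain
$$F^{-1}x_jFg(\delta\Lambda)=i\Bigl(\delta\nabla_j-\tfrac{d-1}2\,\delta x_j\Bigr)g_\delta(\delta\Lambda),\qquad g_\delta(t)=\frac{g(t)}{t+\delta(d-1)/2}.$$
This family is local, since $g_\delta$ converges in $C^\infty$.

A monomial shifts degrees by a bounded amount. For small $\delta$, we may thus insert $\tilde g(\delta\Lambda)$ between its factors, where $\tilde g\in C_c^\infty(0,\infty)$ equals one near the support of $g$. The result is a product of local families.

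(ii) The first bound is immediate. For the second, let $g_*(t)=-t^mg(t)/c_d$. By (A.1), on even functions $Fg(\delta\Lambda)-g_*(\delta\Lambda)T_\delta$ has multipliers $O(\delta)$, supported on degrees $O(1/\delta)$. With (A.3), this gives $|\psi|\lesssim\delta^{1-d}+\delta^{-(d+1)/2}$. Both terms are $O(\delta^{1/2-d})$ because $d\ge2$. ∎

## B Reduction to a Gaussian obstacle problem

Write each $e\in\mathcal B$ as $e=c_e^\top x+T_\delta\nu_e$ with $\nu_e$ even, and define the norm $\|e\|_*=\|e\|+\|\nu_e\|_1$. Then
$$\widetilde{\mathcal L}_n(h+r_ne)=\frac1n\sum_i\epsilon_i^2+2r_n^2J_n(e),$$
where
$$J_n(e)=\frac1{2n}\sum_ie(X_i)^2-\xi_n(e)+\frac{\lambda_n}{r_n^2}\|\mu+\nu_e\|_1,\qquad\xi_n(e)=\frac{\delta^{d/2}}{\sqrt n}\sum_i\epsilon_ie(X_i).$$
By Section 2.3, the rescaled error $\hat e=(\hat h_n-h)/r_n$ satisfies $J_n(\hat e)\le\inf J_n+o_P(1)$. Replacing $h$ by $h_n$ changes $J_n$ by $o_P(1)$ uniformly in $e$, so that case needs no separate treatment.

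### B.1 The dual problem

For even $Z\in L^2$, define
$$J^Z(e)=\frac12\int pe^2-\langle Z,e\rangle+\ell\|\mu+\nu_e\|_1,\qquad D(u)=\frac12\int\frac{(Z-u)^2}{\bar p}-\int T_\delta u\,d\mu .$$
The set $\mathcal C=\{u\in L^2\text{ even}:\|T_\delta u\|_\infty\le\ell\}$ is closed and convex. The functional $D$ is continuous and strongly convex. It therefore has a unique minimizer $u^Z$ on $\mathcal C$, and
$$D(u)-D(u^Z)\ge c\|u-u^Z\|^2,\qquad u\in\mathcal C.\tag{B.1}$$
For a fixed even polynomial $w$ and all $u\in\mathcal C$,
$$|\langle u,w\rangle|=\delta^m|\langle T_\delta u,T^{-1}w\rangle|\lesssim\delta^m.\tag{B.2}$$

**Lemma B.1 (Duality).** *The even function $e^Z=(Z-u^Z)/\bar p$ belongs to $\mathcal B$, and $\|e^Z\|\lesssim1+\|Z\|$. For all $e\in\mathcal B$ and even $Z'\in L^2$,*
$$J^Z(e)-J^Z(e^Z)\ge\frac12\int p(e-e^Z)^2+\langle pe^Z,c_e^\top x\rangle,\tag{B.3}$$
$$\int\bar p\,(e^Z-e^{Z'})^2\le\langle e^Z-e^{Z'},Z-Z'\rangle.\tag{B.4}$$
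*In particular, $Z\mapsto e^Z$ is Lipschitz in $L^2$, uniformly in $n$.*

*Proof.* The norm bound follows from $D(u^Z)\le D(0)$. The first-order condition says that $u^Z$ maximizes $\langle e^Z,u\rangle+\int T_\delta u\,d\mu$ over $\mathcal C$. Hence the functional $T_\delta u\mapsto\langle e^Z,u\rangle$ is bounded in the sup-norm. Its domain contains all even polynomials, so the Riesz theorem gives $e^Z=T_\delta\nu$ for an even measure $\nu$. The maximum then equals $\ell\|\mu+\nu\|_1$. Consequently,
$$\ell\|\mu+\nu_e\|_1\ge\int T_\delta u^Z\,d(\mu+\nu_e)=\ell\|\mu+\nu\|_1+\langle u^Z,e-e^Z\rangle .$$
Expanding the square in $J^Z$ leaves the term $\langle(p-\bar p)e^Z,e-e^Z\rangle$, which equals $\langle pe^Z,c_e^\top x\rangle$ by parity. This proves (B.3).

Adding the first-order conditions for $Z$ and $Z'$ gives $\langle e^Z-e^{Z'},u^Z-u^{Z'}\rangle\ge0$, which is (B.4). ∎

### B.2 Empirical process bounds

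Let $Z_M$ be the even polynomial with $\langle Z_M,e\rangle=\xi_n(P_Me)$ for all even $e$. Then $\mathbb E\|Z_M\|^2\lesssim M^d$. Also, $\xi_n(c^\top x)=|c|\,O_P(\delta^{d/2})$ uniformly in $c$.

**Lemma B.2.** *There are random variables $\kappa_M$ with $\sup_n\mathbb E\kappa_M\lesssim M^{-1/(d+3)}$ such that, with $P_\infty=I$,*
$$|\xi_n(P_{M'}e-P_Me)|\le\kappa_M\|e\|_*,\qquad e\in\mathcal B,\quad M\le M'\le\infty .$$
*Moreover,*
$$\mathbb E\sup_{\|e\|_*\le1}\Bigl|\frac1n\sum_ie(X_i)^2-\int pe^2\Bigr|\lesssim\delta .$$

*Proof.* Put $k=d+3=2m$ and $\Delta_j=P_{2^j}-P_{2^{j-1}}$. Let $\psi_{j,\theta}=\Delta_jT_\delta(\theta,\cdot)$ and $V_j(\theta)=\xi_n(\psi_{j,\theta})$. By (A.1) and (A.3),
$$\delta^d\|\psi_{j,\theta}\|^2\lesssim2^{-3j},\qquad\delta^{d/2}\|\psi_{j,\theta}\|_\infty\lesssim\delta^{-1/2}2^{-j}.$$
Rosenthal's inequality gives
$$\mathbb E|V_j(\theta)|^k\lesssim2^{-3jk/2}+(n\delta)^{1-k/2}2^{-j(k+1)}\lesssim2^{-j(k+1)} .$$

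The operator $\Delta_j$ annihilates linear functions, and $V_j$ has degree at most $2^{j+1}/\delta$. Thus $\xi_n(\Delta_je)=\langle V_j,\nu_j\rangle$ with $\nu_j=P_{2^{j+1}}\nu_e$. We have $\|\nu_j\|_1\lesssim\|\nu_e\|_1$ by (A.2), and $\|\nu_j\|\lesssim2^{jm}\|e\|$ by (A.1). Interpolation gives $\|\nu_j\|_{k/(k-1)}\lesssim2^j\|e\|_*$. By Hölder's inequality, the first claim holds with
$$\kappa_M=C\sum_{2^j>M}2^j\|V_j\|_k .$$

If $\|e\|_*\le1$, then (A.3) gives
$$\|e\|_\infty\le\|P_1e\|_\infty+\|e-P_1e\|_\infty\lesssim\delta^{-d/2}+\delta^{1-m}\lesssim\delta^{1-m}.$$
Now apply the first claim with Rademacher signs in place of the errors, and bound $\xi_n(P_1e)$ by Cauchy–Schwarz. This shows that the unit ball of $\|\cdot\|_*$ has Rademacher complexity $O(\delta^m)$. Symmetrization and contraction bound the expectation in the second claim by $C\delta^{1-m}\delta^m$. ∎

**Lemma B.3 (Truncation of the noise).** *Write $e_M=e^{Z_M}$. For each $\eta>0$ there are $a$ and $M_0$ such that $\mathbb P(\|e_M\|_*>a)\le\eta$ for all $M\ge M_0$ and all $n$. Furthermore,*
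$$\lim_{M\to\infty}\limsup_n\mathbb P\Bigl(\|\hat e-e_M\|+|\inf J_n-J^{Z_M}(e_M)|>\eta\Bigr)=0 .$$

*Proof.* Choose $M_0$, and then $a_0$, so that the event $\{\kappa_{M_0}\le\ell/2,\ \|Z_{M_0}\|\le a_0\}$ has probability at least $1-\eta$. On this event, for $M\ge M_0$,
$$J^{Z_M}(e)-J^{Z_M}(0)\ge c\|e\|^2-(a_0+\ell)\|e\|+\tfrac\ell2\|e\|_*-2\ell\|\mu\|_1 .$$
Choose $a$ so that the right side exceeds $2$ whenever $\|e\|_*\ge a$. By (B.3), $J^{Z_M}(e_M)\le J^{Z_M}(0)$, so $\|e_M\|_*\le a$.

By Lemma B.2, the same lower bound holds for $J_n$ on $\{\|e\|_*=a\}$, up to $o_P(1)$. Since $J_n$ is convex, outside a further event of vanishing probability we have $\|\hat e\|_*\le a$, and $\inf J_n$ is the infimum over this ball.

For any fixed radius $a'$, Lemma B.2 gives
$$\sup_{\|e\|_*\le a'}|J_n(e)-J^{Z_M}(e)|\le a'\kappa_M+o_P(1).\tag{B.5}$$
For a fixed even polynomial $w$, (B.2) gives $\langle\bar pe_M,w\rangle=\langle Z_M,w\rangle+O(\delta^m)=o_P(1)$. Since $\|e_M\|=O_P(1)$, it follows that $\langle e_M,w\rangle=o_P(1)$ for every $w\in L^2$. So the last term of (B.3) is $o_P(1)$ uniformly on the ball.

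By (B.3) and (B.5), both $\|\hat e-e_M\|^2$ and $|\inf J_n-J^{Z_M}(e_M)|$ are at most $Ca\kappa_M+o_P(1)$ on the chosen event. Its probability can be taken arbitrarily close to one, which proves the claim. ∎

### B.3 Gaussian coupling

Let $\mathbb W$ be white noise on the even functions in $L^2$. Define the Gaussian polynomial $Z=\delta^{d/2}P_M\bar q^{1/2}\mathbb W$, that is,
$$\langle Z,e\rangle=\delta^{d/2}\,\mathbb W(\bar q^{1/2}P_Me)\qquad\text{for even }e.\tag{B.6}$$

**Lemma B.4.** *For fixed $M$, there are couplings under which $\mathbb E\|e_M-e^Z\|^2\to0$.*

*Proof.* We use Theorem 1 of Eldan et al. (2020). It concerns $n$ i.i.d. centered vectors in $\mathbb R^k$ of norm at most $b$. It states that their sum divided by $\sqrt n$ is within $\mathcal W_2$-distance $Cb\sqrt{k\log(2n)/n}$ of the centered Gaussian with the same covariance.

The vector $Z_M$ is such a normalized sum in dimension $O(\delta^{-d})=O(\sqrt n)$, except that its summands have norm $O(|\epsilon_i|)$. Truncate $\epsilon_i$ at $\log n$ and recenter it given $X_i$. By the moment bound, this changes $Z_M$ by $o(1)$ in mean square, and it changes $q$ by $o(1)$ uniformly. The latter changes (B.6) by $o(1)$ in mean square. The cited theorem applies to the truncated sum, so there is a coupling with $\mathbb E\|Z_M-Z\|^2\to0$. Now use (B.4). ∎

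## C The Gaussian obstacle problem

In this appendix, $Z$ is given by (B.6) and $e=e^Z$.

### C.1 Asymptotic normality

**Proposition C.1.** *For each fixed $M$ there is an even nonnegative $s_M\in L^2$, depending on $\mu$ only through $f$, such that*
$$\int\mathcal W_2^2\bigl(\mathrm{Law}(e(x)),\mathcal N(0,s_M(x)^2)\bigr)\,dx\to0 .$$
*Moreover, $\operatorname{Var}\Psi(e)\to0$ for every Lipschitz functional $\Psi$ on $L^2$.*

*Proof.* The covariance operator of $Z$ has norm $O(\delta^d)$. The second claim therefore follows from (B.4) and the Gaussian Poincaré inequality.

We turn to the first claim. Constants may depend on $M$. Both $\mathbb E\|Z\|^2$ and $\mathbb E\|Z-u^Z\|^2$ are bounded. Let $D_f$ denote $D$ with $\mu$ replaced by $f\,d\theta$, and let $u_f$ be its minimizer on $\mathcal C$.

**Step 1: Smoothing.** Let $H=\exp((\delta/L)^2\Delta_{\mathbb S})$ be the heat operator, with $L$ large, and let $U=T_\delta^{-1}H$ on even functions. By (A.1), the multipliers of $FU$ equal
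$$-c_d^{-1}(\delta l)^m\exp\bigl(-(\delta l/L)^2\bigr)+o(1)\tag{C.1}$$
uniformly in even $l$. In particular, $\|U\|\le C_L$.

Let $\mathcal V$ be the set of even measurable $v$ with $|v|\le\ell$. Since $H$ is a Markov operator, $U\mathcal V\subset\mathcal C$. Also $v_f:=T_\delta u_f\in\mathcal V$ and $Uv_f=Hu_f$.

Write $Z-Hu_f=H(Z-u_f)+(Z-HZ)$. We have $\|Z-HZ\|\le CL^{-2}\|Z\|$ and $\|Hf-f\|_1\to0$. By Jensen's inequality, uniformly in $y\in L^2$,
$$\int(Hy)^2/\bar p\le\int y^2H(1/\bar p)=(1+o(1))\int y^2/\bar p .$$
Together these give
$$\mathbb ED_f(Uv_f)\le\mathbb ED_f(u_f)+CL^{-2}+o(1).\tag{C.2}$$

**Step 2: Removal of the singular part.** Fix $L$ and $\eta>0$. Choose two disjoint symmetric compact null sets that carry the positive and negative parts of $\mu_{\rm s}$, up to mass $\eta$. Enclose them in disjoint symmetric open sets $O_\pm$. Let $v'=\pm\ell$ on $O_\pm$ and $v'=v_f$ elsewhere.

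Then $Hv'\to\pm\ell$ uniformly on the compact sets, so
$$\int Hv'\,d\mu_{\rm s}\ge\ell\|\mu_{\rm s}\|_1-C\eta-o(1).$$
Since $\|U\|\le C_L$ and $f\in L^1$, we can take $O_\pm$ of such small measure that $\mathbb E|D_f(Uv')-D_f(Uv_f)|\le\eta+o(1)$. On $\mathcal C$ we have $D_f\le D+\ell\|\mu_{\rm s}\|_1$. Hence
$$\mathbb ED_f(u^Z)\le\mathbb ED(Uv')+\ell\|\mu_{\rm s}\|_1\le\mathbb ED_f(u_f)+C(L^{-2}+\eta)+o(1).$$
As $L$ and $\eta$ are arbitrary, (B.1) gives $\mathbb E\|u^Z-u_f\|^2\to0$. We may therefore assume from now on that $\mu=f\,d\theta$.

**Step 3: Local operators.** Fix $\eta\in(0,1)$ and take $L^{-2}\le\eta$. In bounds written as $C\eta$, the constant does not depend on $\eta$ or on the choices below. Each of the following approximations can be made as accurate as we wish.

- By (C.1), approximate $U$ in operator norm, for small $\delta$, by $Fg(\delta\Lambda)$ with $g\in C_c^\infty(0,\infty)$.
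- Approximate $1/\bar p$ and $\bar q^{1/2}$ uniformly by positive even polynomials $w_0$ and $w_1$.
- Approximate $\varphi(\cdot/M)$ in $L^2(t^{d-1}dt)$ by $g_1\in C_c^\infty(0,\infty)$.
- Approximate $f$ in $L^1$ by an even continuous function $f^\circ$.

The field $\widetilde{\mathbb W}=F\mathbb W$ is again white noise. Define
$$S_0=g(\delta\Lambda)Fw_0Fg(\delta\Lambda),\qquad S_1=g_1(\delta\Lambda)Fw_1F,\qquad S_2=g(\delta\Lambda)Fw_0FS_1,$$
and let $G_j=\delta^{d/2}S_j\widetilde{\mathbb W}$ for $j=1,2$. All three families are local by Lemma A.1, and $S_0$ is positive semidefinite. The field $FG_1=\delta^{d/2}g_1(\delta\Lambda)w_1\mathbb W$ approximates $Z$ in mean square.

Expand the square in $D(Uv)$. With sufficiently accurate choices, for small $\delta$ we have $\|U-Fg(\delta\Lambda)\|\le\eta$, $\mathbb E\|Z-FG_1\|^2\le\eta$, and
$$\mathbb E\sup_{v\in\mathcal V}\Bigl|D(Uv)-\frac12\int\frac{Z^2}{\bar p}-\frac12\langle v,S_0v\rangle+\langle G_2+f^\circ,v\rangle\Bigr|\le\eta.\tag{C.3}$$

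**Step 4: Independent cells.** Radial projection identifies $\mathbb S/\pm$, up to a null set, with $d+1$ faces of the cube $[-1,1]^{d+1}$. Divide each face into cubes of side $2/\lceil1/(R\delta)\rceil$, and call their images *cells*. Each cell $Q$ has measure $|Q|\asymp(R\delta)^d$.

The set of points within distance $t$ of a cell boundary has measure $O(t/(R\delta))$. Hence every local family $S$ satisfies
$$\iint_{\theta,\theta'\text{ in different cells}}\bigl(|S|+\delta^d|S|^2\bigr)\le C_S/R.\tag{C.4}$$
Set $G_j^\square=\delta^{d/2}\sum_Q1_QS_j1_Q\widetilde{\mathbb W}$ and
$$D^\square(v)=\sum_Q\Bigl\{\frac12\langle1_Qv,(S_0+\eta)1_Qv\rangle-\langle G_2^\square+f^\circ,1_Qv\rangle\Bigr\}.$$
Take $R$ large. Then (C.4) gives $\mathbb E\|G_j-G_j^\square\|^2\le\eta^2$. Since $|v|\le\ell$, it also bounds the interactions between cells uniformly over $\mathcal V$. With (C.3), we get
$$\mathbb E\sup_{v\in\mathcal V}\Bigl|D(Uv)-\frac12\int\frac{Z^2}{\bar p}-D^\square(v)\Bigr|\le C\eta.\tag{C.5}$$

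The strongly convex functional $D^\square$ has a unique minimizer $v^\square$ on $\mathcal V$, which can be computed cell by cell. The restrictions of $v^\square$ and $G_1^\square$ to $Q$ are measurable functions of $1_Q\widetilde{\mathbb W}$. They are therefore independent across cells.

By (C.2) and (C.5), $\mathbb ED(Uv^\square)\le\mathbb E\min_{\mathcal C}D+C\eta+o(1)$, and
$$\Bigl|\mathbb E\min_{\mathcal C}D-\frac12\mathbb E\int\frac{Z^2}{\bar p}-\mathbb E\min_{\mathcal V}D^\square\Bigr|\le C\eta+o(1).\tag{C.6}$$
By (B.1), $\mathbb E\|u^Z-Uv^\square\|^2\le C\eta+o(1)$. Choose $g_2\in C_c^\infty(0,\infty)$ with $|g_2|\le1$ and $g_2=1$ on the support of $g_1$. Since $\bar pe=Z-u^Z$, we conclude that
$$\mathbb E\|\bar pe-y\|^2\le C\eta+o(1),\qquad y:=Fg_2(\delta\Lambda)G_1^\square-Fg(\delta\Lambda)v^\square.\tag{C.7}$$

**Step 5: Central limit theorem.** Let $\psi_2$ and $\psi$ be the kernels of the two operators in (C.7). Then $y(x)$ is the sum of the independent variables
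$$y_Q(x)=\int_Q\bigl(\psi_2(x,\theta)G_1^\square(\theta)-\psi(x,\theta)v^\square(\theta)\bigr)\,d\theta .$$
The field $v^\square$ is bounded, and $G_1^\square$ is Gaussian with bounded variance. By Minkowski's inequality,
$$(\mathbb Ey_Q(x)^4)^{1/4}\lesssim b_Q(x):=\int_Q(|\psi_2|+|\psi|)(x,\theta)\,d\theta .$$
Lemma A.1(ii) and Cauchy–Schwarz give $\max_Qb_Q(x)\lesssim\delta^{1/2}$ and $\sum_Qb_Q(x)^2\lesssim1$. So $\operatorname{Var}y(x)$ is bounded and $\sum_Q\mathbb Ey_Q(x)^4\lesssim\delta$, uniformly in $x$.

Apply Lyapunov's theorem along subsequences on which the variance converges. Weak convergence together with convergence of second moments is $\mathcal W_2$-convergence. Hence the $\mathcal W_2$-distance between the law of $y(x)$ and the Gaussian with the same mean and variance tends to zero, uniformly in $x$.

Let $\beta_n(x)$ and $\sigma_n(x)$ be the mean and standard deviation of $e(x)$. Since $\eta$ in (C.7) is arbitrary,
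$$\int\mathcal W_2^2\bigl(\mathrm{Law}(e(x)),\mathcal N(\beta_n(x),\sigma_n(x)^2)\bigr)\,dx\to0.\tag{C.8}$$
It remains to show that $\beta_n\to0$ and that $\sigma_n$ converges in $L^2$.

**Step 6: Compactness and vanishing bias.** Let $O$ be a rotation. The set $\mathcal C$ is rotation invariant. Therefore $e\circ O$ has the law of the solution $e'$ for the data $(\bar p\circ O,\bar q\circ O,f\circ O)$.

Construct $e'$ from the same white noise as $e$, and let $D'$ and $u'$ be its dual functional and minimizer. By (B.1) and optimality of $u'$,
$$c\|u^Z-u'\|^2\le|D-D'|(u^Z)+|D-D'|(u').$$
Taking expectations gives, uniformly in $n$,
$$\mathbb E\|e-e'\|^2\lesssim\|\bar p-\bar p\circ O\|_\infty+\|\bar q-\bar q\circ O\|_\infty+\|f-f\circ O\|_1 .$$
The left side dominates $\|\beta_n-\beta_n\circ O\|^2+\|\sigma_n-\sigma_n\circ O\|^2$. The right side tends to zero as $O\to I$. By the Kolmogorov–Riesz criterion, the bounded sequences $\beta_n$ and $\sigma_n$ are relatively compact in $L^2$.

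By (B.2), $\bar p\beta_n=-\mathbb Eu^Z$ tends weakly to zero. Hence $\beta_n\to0$ in $L^2$.

**Step 7: Convergence of the variance.** We first show that $\mathbb E\min D$ converges. Fix the choices of Steps 3 and 4, and fix $\theta$ in the interior of a face. Parametrize a cell $Q$ containing $\theta$ by $[0,1]^d$, and divide its term in $D^\square$ by $|Q|$.

By locality, the rescaled kernels of $S_0$ and $S_2$ converge boundedly and pointwise on $[0,1]^d\times[0,1]^d$. The rescaled Jacobian and $f^\circ$ converge uniformly. Realize the noise for all $\delta$ from one white noise on $[0,1]^d$. The cell functional then converges in $L^1(\mathbb P)$, uniformly over $|v|\le\ell$. Its expected minimum is therefore bounded and convergent.

Integrating over $\theta$ shows that $\mathbb E\min D^\square$ converges. Locality of $P_M$ shows that $\mathbb E\int Z^2/\bar p$ converges. Since $\eta$ in (C.6) is arbitrary, $\mathbb E\min D$ converges.

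Now let $w$ be even and continuous, and let $D_t$ be $D$ with $1/\bar p$ replaced by $1/\bar p+tw$. For small $|t|$, the preceding argument shows that $\mathbb E\min D_t$ converges. By (B.1), for $u\in\mathcal C$,
$$D_t(u)-D_t(u^Z)\ge(c-C|t|)\|u-u^Z\|^2-C|t|\,\|Z-u^Z\|\,\|u-u^Z\|\ge-Ct^2\|Z-u^Z\|^2 .$$
Thus, uniformly in $n$,
$$\mathbb E\min D_t=\mathbb E\min D+\frac t2\int w\bar p^2(\beta_n^2+\sigma_n^2)+O(t^2).$$
Letting $n\to\infty$ and then $t\to0$ shows that $\int w\bar p^2\sigma_n^2$ converges. So the relatively compact sequence of even nonnegative functions $\sigma_n$ has a single limit point $s_M$. With (C.8), this proves the proposition. ∎

### C.2 Nondegeneracy

**Lemma C.2.** *For every symmetric set $\mathcal E\subset\mathbb S$ of positive measure, $\inf_M\int_{\mathcal E}s_M^2>0$.*

*Proof.* Constants in this proof do not depend on $M$. Let $\Pi$ be the orthogonal projection onto the functions $\bar q^{1/2}1_{\mathcal E}w$, with $w$ an even polynomial of degree at most $1/\delta$. Then $\mathbb W'=(I-2\Pi)\mathbb W$ is white noise. Let $Z',u',e'$ be the objects built from it. We have
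$$Z-Z'=2P_My,\qquad y:=\delta^{d/2}\bar q^{1/2}\Pi\mathbb W .$$
The function $y$ vanishes outside $\mathcal E$, and $\mathbb E\|y\|^2\lesssim1$.

Fix a nonzero $g\in C_c^\infty(0,1)$. The operator $\Gamma=g(\delta\Lambda)T_\delta$ is bounded on $L^2$, uniformly in $\delta$. Its rows $\psi_\theta$ are even polynomials of degree at most $1/\delta$, with $\delta^d\|\psi_\theta\|^2\asymp1$. The Gaussian field
$$\Gamma y(\theta)=\delta^{d/2}\,\mathbb W(\bar q^{1/2}1_{\mathcal E}\psi_\theta)$$
has bounded variance, and the integral of this variance over $\theta$ is at least $c|\mathcal E|$. The variance is thus bounded below on a set whose measure is bounded below.

On the other hand, $\Gamma P_M=\Gamma$ gives
$$2\Gamma y=g(\delta\Lambda)T_\delta(u^Z-u')+\Gamma\bigl(\bar p(e-e')\bigr).$$
The first term is bounded by $C\ell$, because $u^Z,u'\in\mathcal C$. A nondegenerate Gaussian exceeds any fixed bound with positive probability. Hence, for large $n$,
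$$\mathbb E\|e-e'\|^2\gtrsim\int\mathbb E\bigl(2|\Gamma y(\theta)|-C\ell\bigr)_+^2\,d\theta\ge c_{\mathcal E}>0 .$$

By (B.4), and because $e$ and $e'$ have the same law,
$$\mathbb E\|e-e'\|^2\lesssim\mathbb E\langle P_M(e-e'),y\rangle\lesssim\bigl(\mathbb E\|1_{\mathcal E}P_Me\|^2\bigr)^{1/2}.$$
By (A.2) and Cauchy–Schwarz, $\mathbb E(P_Me(x))^2\lesssim\int|P_M(x,x')|\,\mathbb Ee(x')^2\,dx'$. Proposition C.1 gives $\mathbb Ee^2\to s_M^2$ in $L^1$, and $|P_M|$ is a bounded multiple of an approximate identity. Therefore
$$\limsup_n\mathbb E\|1_{\mathcal E}P_Me\|^2\lesssim\int_{\mathcal E}s_M^2 .$$
Combining the last three displays proves the lemma. ∎

## D Proofs of the main results

### D.1 Proof of Theorem 3.1

By Lemma B.4, the conclusions of Proposition C.1 hold for $e_M$. In particular, $\|e_M\|\to\|s_M\|$ in $L^2(\mathbb P)$. By Lemma B.3, there is a constant $a$ with $\|s_M\|\le a$ for all large $M$. For large $M,M'$ and any $\eta>0$,
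$$\|s_M-s_{M'}\|^2\le\limsup_n\mathbb E\|e_M-e_{M'}\|^2\le\eta^2+4a^2\limsup_n\mathbb P(\|e_M-e_{M'}\|>\eta).$$
Lemma B.3 now shows that $s_M$ is Cauchy in $L^2$. Its limit $s$ is even, and it is positive almost everywhere by Lemma C.2.

The bounded Lipschitz distance between the laws of $\hat e(x)$ and $e_M(x)$ has integral at most $\mathbb E\min(2,\|\hat e-e_M\|)$. Let $n\to\infty$ and then $M\to\infty$. It follows that the bounded Lipschitz distance between the law of $\hat e(x)$ and $\mathcal N(0,s(x)^2)$ tends to zero in measure. Pólya's theorem along almost everywhere convergent subsequences, followed by dominated convergence, gives (i).

Let $\chi(x,t)$ be bounded, measurable, and uniformly Lipschitz in $t$. Then $e\mapsto\int\chi(x,e(x))\,dx$ is Lipschitz on $L^2$. Proposition C.1 and Lemma B.3 give
$$\int\chi(x,\hat e(x))\,dx\to\int\mathbb E\chi(x,s(x)\zeta)\,dx\quad\text{in probability},\qquad\zeta\sim\mathcal N(0,1).$$
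By Assumption 1, $X/|X|$ has a density $\pi$ on $\mathbb S$. For bounded Lipschitz $\chi_0$, take
$$\chi(x,t)=\chi_0(t/s(x))\,\pi(x)\,1\{s(x)\ge\eta,\ \pi(x)\le1/\eta\},$$
and let $\eta\to0$. This shows that the law of $t_n$ under $P_X$ converges weakly to $\mathcal N(0,1)$ in probability, which is (ii).

The same argument with the Lipschitz functional $e\mapsto(\int pe^2)^{1/2}$ gives (iii). Finally, $e_M$ depends on the estimator only through $\ell$, so Lemma B.3 gives the equivalence of any two estimators. ∎

### D.2 Proof of Theorem 3.2

At each $x$, the subsample predictions are i.i.d. Center them at $h(x)$, divide by $r_Ns(x)$, and let $\hat\Phi_x$ be their empirical distribution function. Theorem 3.1(i) and the Dvoretzky–Kiefer–Wolfowitz inequality give
$$\int\mathbb E\|\hat\Phi_x-\Phi\|_\infty\,dx\le CB_n^{-1/2}+o(1).$$
The quartiles of $\hat\Phi_x$ therefore converge to $\pm z_{3/4}$ in $\mathbb P\otimes dx$-measure, which is the first claim. By absolute continuity and homogeneity, this convergence also holds in $\mathbb P\otimes P_X$-measure.

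The event $h(x)\in\mathrm{CI}_n(x)$ is the event $|t_n(x)|\le z_{1-\alpha/2}\,\hat\sigma_n(x)/(r_ns(x))$. The two coverage statements now follow from parts (i) and (ii) of Theorem 3.1. ∎

### D.3 Proof of Theorem 4.1

It suffices to construct a nearly optimal network on the sampled units. We do so by positive quadrature, which is also used for fixed ReLU features by Liu et al. (2025).

If points $\theta_k$ have covering radius at most $c/N$, there are weights $\omega_k\ge0$ for which $\sum_k\omega_kw(\theta_k)=\int w$ for all polynomials $w$ of degree at most $4N$ (Mhaskar et al., 2001; Narcowich et al., 2006). A union bound over a net shows that our sample has covering radius $O_P((\log K_n/K_n)^{1/d})=o_P(\delta)$. So, with probability tending to one, such weights exist for a sequence $N$ with $N\delta\to\infty$.

Let $\mathsf K_N$ be a Jackson kernel. It is a nonnegative zonal polynomial of degree at most $N$, with integral one and multipliers $1-O(l^2/N^2)$. It is at least $cN^d$ within distance $c/N$ of its center. Applying the quadrature to $\mathsf K_N$ shows that every cap of radius $1/N$ carries weight $O(N^{-d})$.

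**Step 1: A polynomial source.** Fix $M$ and $L\ge M$, and work on the event $\|e_M\|_*\le a$ from Lemma B.3. Write $\nu=\nu_{e_M}$ and $\mathsf K=\mathsf K_{\lceil L/\delta\rceil}$. Let $f_\delta$ be the projection of $f$ onto degrees at most $1/\delta$, and put $\gamma=f_\delta+\mathsf K\nu$. This polynomial has degree $o(N)$. By (A.1), and since $f\in L^2$,
$$\|\gamma\|\le C(1+L^ma),\qquad\|\gamma\|_1\le\|\mu+\nu\|_1+o(1),\qquad\|T_\delta(\gamma-f)-\mathsf Ke_M\|\to0 .$$
As in Step 1 of Proposition C.1,
$$\frac12\int p(\mathsf Ke_M)^2-\langle Z_M,\mathsf Ke_M\rangle\le\frac12\int pe_M^2-\langle Z_M,e_M\rangle+Ca\frac{M^2}{L^2}\|Z_M\|+o(1).$$

**Step 2: Discretization.** Let $\mu'$ place mass $\omega_k\gamma(\theta_k)$ at $\theta_k$. Average the inequality $|\gamma(\theta_k)|\le|\gamma(\theta)|+|\gamma(\theta_k)-\gamma(\theta)|$ against $\omega_k\mathsf K_N(\theta_k,\theta)\,d\theta$. Cauchy–Schwarz and exactness of the quadrature give
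$$\sum_k\omega_k|\gamma(\theta_k)|\le\|\gamma\|_1+\bigl(2\langle\gamma,\gamma-\mathsf K_N\gamma\rangle\bigr)^{1/2}=\|\gamma\|_1+o(1).$$

By exactness, $\mu'-\gamma$ has no harmonics of degree at most $N$, and its higher harmonics are those of $\mu'$. By (A.2) and the bound on the weight of caps,
$$\sup_x\sum_k\omega_k\bigl|\varphi(\Lambda/(2^jN))(x,\theta_k)\bigr|\lesssim2^{jd}.$$
Cauchy–Schwarz then gives
$$\|\varphi(\Lambda/(2^jN))\mu'\|^2\lesssim2^{jd}\sum_k\omega_k\gamma(\theta_k)^2=2^{jd}\|\gamma\|^2 .$$
Summing over dyadic ranges of degrees and using $2m-d=3$,
$$\|T_\delta(\mu'-\gamma)\|^2\lesssim\sum_{j\ge1}(2^jN\delta)^{-2m}2^{jd}\|\gamma\|^2\lesssim(N\delta)^{-2m}\|\gamma\|^2\to0 .$$

**Step 3: Comparison.** Take output weights $W_k=\omega_k\gamma(\theta_k)$. Choose the skip connection so that the network equals $h+r_ne'$, where $e'=T_\delta(\mu'-f)$. For large $n$ we have $\|e'\|_*\le C(1+a)$, with $C$ independent of $M$ and $L$.

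By (B.5) and Steps 1 and 2, the criterion of this network, normalized in the same way as $J_n$, is at most
$$J^{Z_M}(e_M)+C(1+a)\kappa_M+Ca\frac{M^2}{L^2}\|Z_M\|+o_P(1).$$
Let $n$, $L$ and $M$ tend to infinity in this order, and recall that the event $\|e_M\|_*\le a$ can be given probability arbitrarily close to one. By Lemma B.3, the minimum of the random weight criterion is at most $\inf\mathcal L_n+o_P(r_n^2)$. This is Assumption 3. ∎
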